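# OPTIMAL LOGARITHMIC REGULARITY OF THE DENSITY FOR THE EVOLUTIONARY COMPRESSIBLE NAVIER–STOKES EQUATIONS

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a sharp regularity estimate for the density of weak solutions to the barotropic compressible Navier–Stokes equations with constant viscosities. For every renormalized solution with bounded energy, and in the whole Lions–Feireisl range $\gamma>d/2$, a Fisher information of logarithmic order is propagated in time. In particular, for initial densities of bounded variation, $\sqrt\rho$ has the modulus of continuity $1/|\log|h||$ in $L^2$. Vacuum, unbounded densities and no-slip Lipschitz boundaries are allowed. A three-dimensional example shows that this modulus is optimal. The estimates previously available for the coupled system were doubly logarithmic, periodic, and restricted to square integrable densities.

**Contents.** 1. Introduction. 2. The setting and the main results. 3. Estimates at a fixed scale. 4. Proof of the regularity results. 5. Proof of the optimality result. A. Control of the square function. B. Contraction by two shears.

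## 1 Introduction

Throughout, $d\in\{2,3\}$ and $\Omega$ is a bounded Lipschitz domain of $\mathbb R^d$ or a flat torus. We study the barotropic Navier–Stokes equations on $(0,T)\times\Omega$:
$$\partial_t\rho+\operatorname{div}(\rho u)=0,\tag{1.1a}$$
$$\partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)-\mu\Delta u-(\mu+\lambda)\nabla\operatorname{div}u+\nabla p(\rho)=f.\tag{1.1b}$$
Here $\rho\ge0$ is the density, $u$ the velocity and $f$ a force. The viscosities are constant, with $\mu>0$ and $\nu:=2\mu+\lambda>0$, and $u=0$ on $\partial\Omega$. The pressure $p\in C^1([0,\infty))$ satisfies $p(0)=0$ and
$$a_0s^{\gamma-1}-a_1\le p'(s)\le a_0^{-1}s^{\gamma-1}+a_1,\qquad a_0>0,\quad a_1\ge0,\quad \gamma>d/2.\tag{1.2}$$
The isentropic law $p(\rho)=a\rho^\gamma$ is covered, with $a_1=0$.

Global weak solutions were constructed by Lions [20], by Feireisl, Novotný and Petzeltová [14] down to $\gamma>d/2$, and by Feireisl [13] for non-monotone laws of type (1.2). The central step is the compactness of the density. It is obtained through weak limits and gives no modulus of continuity. It is therefore natural to ask how regular the density of such a solution is.

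For a bounded scalar carried by a divergence-free field the answer is known. After the work of Crippa and De Lellis [11] and Léger [19], Bruè and Nguyen [10] showed that an $H^1$ field propagates one logarithmic derivative in $L^2$, and no more. Other approaches are given in [9, 18, 22]. These results require bounds on the divergence and on the scalar, and neither is available for (1.1).

For the coupled system, quantitative estimates are due to Bresch and Jabin [7], building on [4]. They work on the torus with a square integrable density, which requires $\gamma>9/5$ when $d=3$. Their estimate contains transported weights, and removing the weights leaves a negative power of $\log|\log h|$; see [8, Section 4.2], where this is computed for a Stokes-like model. The question of lowering $\gamma$ by means of Feireisl's truncations is raised in [8, Section 5].

We determine the optimal regularity under (1.2). In short, our estimate is
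$$\sup_{0\le t\le T}\mathcal I_{\log}(\rho(t))\le C\big(1+\mathcal I_{\log}(\rho(0))\big),\qquad \mathcal I_{\log}(\rho)=\int_0^1\!\!\int\frac{|\nabla e^{\tau\Delta}\rho|^2}{e^{\tau\Delta}\rho}\,dx\,(\log\tau)^2\,d\tau.$$
It gives $\sqrt\rho$ one logarithmic derivative in $L^2$, whatever the value of $\gamma$. It is thus a logarithmic analogue, for constant viscosities, of the Bresch–Desjardins estimate [6], which controls $\nabla\sqrt\rho$ for certain density-dependent viscosities.

The proof follows the entropy lost when the density is averaged at a scale $\varepsilon$. This is Lions' defect measure at a fixed scale, and we combine it with the effective viscous flux [20] and Feireisl's truncations [12]. The entropy flux across scales is written with the heat semigroup, as in [2], and averaged over many scales, as in [4, 18]. The heat flow and square-summable remainders are also used in [9] for divergence-free fields. The new ingredient is a bound on this flux by $\nabla u$ times a square function, whose $L^{\gamma+1}$ norm is controlled by the damping due to the pressure. The damping then compensates exactly for the lack of a bound on $\rho$.

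As far as we know, this is the first explicit modulus of continuity for weak solutions of the evolution problem in a bounded domain or with non square integrable densities, and the first optimal one in any setting. We also obtain an estimate that is uniform in time. We do not treat the anisotropic viscosities of [7], nor its pressure laws that oscillate at infinity.

Section 2 states the results. Section 3 establishes the entropy balance at a fixed scale. Section 4 estimates the flux and proves the regularity theorems. Section 5 constructs the example. Two technical lemmas are proved in the appendices.

## 2 The setting and the main results

### 2.1 Definition of weak solutions, entropy gap

If $\Omega$ is a domain, we fix a flat torus $\mathbb T$ containing $\overline\Omega$ and extend $\rho$ and $u$ by zero. Otherwise $\mathbb T=\Omega$, and $H_0^1$ means $H^1$. The norm of $L^q(\mathbb T)$ is written $\|\cdot\|_q$, and Fourier coefficients are normalized so that Parseval's identity holds.

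**Definition 2.1.** A pair $(\rho,u)$ is a *renormalized solution with bound $K$* on $(0,T)$ if the following conditions hold.

1. $0\le\rho\in C([0,T];L^1(\Omega))$, $u\in L^2(0,T;H^1_0(\Omega))$, and
$$\sup_t\int\rho^\gamma+\operatorname*{ess\,sup}_t\int\rho|u|^2+\int_0^T\|u\|_{H^1}^2\,dt\le K.$$
2. For $\beta(s)=s$, and for every $\beta\in C^1([0,\infty))$ that is constant near infinity,
$$\partial_t\beta(\rho)+\operatorname{div}(\beta(\rho)u)+(\rho\beta'(\rho)-\beta(\rho))\operatorname{div}u=0\quad\text{in }\mathcal D'((0,T)\times\mathbb T).\tag{2.1}$$
3. Equation (1.1b) holds in $\mathcal D'((0,T)\times\Omega)$ with $f=f_1+f_2$. Here $f_1$ is a measure of total variation at most $K$, and $\operatorname{div}f_2=0$ with $\|f_2\|_{L^2(0,T;H^{-1})}\le K$.

**Remark 2.1.** The finite energy solutions of [13, 14, 20], with $f=\rho f_0$ and $f_0$ bounded, satisfy this definition with $K$ determined by the data. See [23] for the strong continuity of $\rho$ in time. We use neither an energy inequality nor any property of the approximation scheme.

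Set $\Phi(s)=s\log s$, $H(\rho)=\int\Phi(\rho)$, $I(\rho)=\int|\nabla\rho|^2/\rho$ and $P_\tau=e^{\tau\Delta}$. The *entropy gap* at scale $\ell$ is
$$G(\rho,\ell)=H(\rho)-H(P_{\ell^2}\rho)=\int_0^{\ell^2}I(P_\tau\rho)\,d\tau.$$
It is nonnegative and nondecreasing in $\ell$. With this notation, $\mathcal I_{\log}(\rho)=\int_0^1I(P_\tau\rho)(\log\tau)^2d\tau$. We also write
$$\delta_hF=F(\cdot+h)-F,\qquad \omega_q(F,\ell)=\sup_{|h|\le\ell}\|\delta_hF\|_q,\qquad \ell_j=\exp(-2^j).$$

### 2.2 Main result: propagation of regularity

**Theorem 2.2 (Propagation of logarithmic regularity).** *Assume (1.2). Let $(\rho,u)$ be a renormalized solution with bound $K$, and let $\rho_0=\rho(0)$. There is a constant $C$, depending only on $\Omega,\mathbb T,T,K,\mu,\lambda,\gamma,a_0,a_1$, such that*
$$\sup_{0\le t\le T}\mathcal I_{\log}(\rho(t))\le C\big(1+\mathcal I_{\log}(\rho_0)\big).\tag{2.2}$$
*More precisely, with no assumption on $\rho_0$, there are numbers $c_j\ge0$ with $\sum_jc_j\le C$ such that, for every integer $J\ge0$,*
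$$\sup_{0\le t\le T}G(\rho(t),\ell_J)\le C\sum_{j=0}^J8^{j-J}\big(G(\rho_0,\ell_j)+4^{-j}c_j\big).\tag{2.3}$$

**Corollary 2.3.** *Assume in addition that $\mathcal I_{\log}(\rho_0)<\infty$. This holds if $\rho_0\in BV(\mathbb T)$, or if $\rho_0\in W^{s,1}(\mathbb T)$ for some $s>0$. Then, for $t\le T$ and $0<|h|\le1/2$,*
$$\|\delta_h\sqrt{\rho(t)}\|_2\le\frac{C}{|\log|h||},\qquad \sum_\xi\log^2(2+|\xi|)\,\big|\widehat{\sqrt{\rho(t)}}(\xi)\big|^2\le C,$$
*where $C$ now also depends on $\mathcal I_{\log}(\rho_0)$.*

**Theorem 2.4 (Optimality).** *Let $\Omega=(\mathbb R/2\pi\mathbb Z)^3$, $T=1$ and $p(\rho)=\rho^\gamma$. There are renormalized solutions $(\rho_n,u_n)$ with a common bound $K$ such that $1/2\le\rho_n\le3/2$, the sequence $\rho_n(0)$ is bounded in $BV$, and, for some $c>0$ and all large $n$,*
$$\omega_2\big(\sqrt{\rho_n(1)},2^{-n}\big)\ge c/n.$$
*Hence the modulus in Corollary 2.3 cannot be replaced by any $o(1/|\log|h||)$. Moreover, (2.2) fails if the weight $(\log\tau)^2$ is replaced by $|\log\tau|^\theta$ with $\theta>2$.*

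**Theorem 2.5 (Large times).** *Assume (1.2) with $a_1=0$. Let $(\rho,u)$ be a renormalized solution with the same bound $K$ on every interval $(t,t+1)$, $t\ge0$. There are $\theta=\theta(\gamma)>0$ and a constant $C$, depending on the solution only through $K$, such that*
$$G(\rho(t),\ell)\le C\big((1+t)^{-1/\gamma}+|\log\ell|^{-\theta}\big),\qquad t\ge0,\quad 0<\ell\le1/2.$$

**Remark 2.2 (Comments on the statements).**

- Theorem 2.4 shows optimality within the class of forces of Definition 2.1. We do not know whether smoother forces give a better exponent.
- Theorem 2.5 is a quantitative form of the asymptotic compactness of Feireisl and Petzeltová [15]. Its hypothesis holds, for instance, for isentropic flows with bounded $f_0$ when $d=3$ and $\gamma>5/3$ [16]. We do not claim that $\theta$ is optimal.

## 3 Estimates at a fixed scale

We set
$$r=\gamma+1>2,\qquad \kappa=\tfrac12\min(\gamma-1,1),\qquad \sigma_0=1-\tfrac d{2\gamma}>0,\qquad \sigma=\min(\sigma_0,\tfrac18),$$
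and $T_k(s)=\min(s,k)$. The constants $c,C>0$ never depend on the truncation level $k$ or on the scales $\varepsilon,\ell\in(0,1/2]$. The case $\rho\equiv0$ is trivial and is excluded.

### 3.1 Averaging operators and properties

**Lemma 3.1.** *Let $\rho,\rho'\ge0$ satisfy $\int\rho^\gamma\le K$ and $\int\rho'^\gamma\le K$. Let $\chi$ be an even, continuous, positive probability density on $\mathbb R^d$, and let $\chi_\ell=\ell^{-d}\chi(\cdot/\ell)$.*

*(i) $|H(\rho)-H(\rho')|\le C\|\rho-\rho'\|_1^{1/2}$. In particular $G(\rho,\ell)\le C$ and $|G(\rho,\ell)-G(T_k\rho,\ell)|\le Ck^{-\kappa}$.*

*(ii) $\omega_q(F,\ell)^q\le C\int\chi_\ell(h)\|\delta_hF\|_q^q\,dh$. The converse inequality holds if $\chi$ has a finite moment of order $q$. Also $\sum_{|\xi|\ge1/\ell}|\hat F(\xi)|^2\le C\omega_2(F,\ell)^2$.*

*(iii) $\int(\chi*\chi)_\ell(h)\|\delta_h\sqrt\rho\|_2^2\,dh\le4\big(H(\rho)-H(\chi_\ell*\rho)\big)$. In particular $\omega_2(\sqrt\rho,\ell)^2\le CG(\rho,\ell)$.*

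*(iv) For every bounded random variable $X\ge0$, $\ \mathbb E\Phi(X)-\Phi(\mathbb EX)\le(\operatorname{Var}X)^{1/2}$.*

*Proof.* For (i), integrate
$$|\Phi(s)-\Phi(t)|\le C|s-t|^{1/2}+C|s-t|(s+t)^{(\gamma-1)/2}$$
and apply the Cauchy–Schwarz inequality. For the truncation, use $\|\rho-T_k\rho\|_1\le Kk^{1-\gamma}$.

For (ii), average $\|\delta_hF\|_q\le\|\delta_zF\|_q+\|\delta_{h-z}F\|_q$ over $|z|\le\ell$. The converse follows from $\|\delta_hF\|_q\le(1+|h|/\ell)\,\omega_q(F,\ell)$. It gives $\|F-P_{\ell^2}F\|_2\le C\omega_2(F,\ell)$, which implies the last bound.

For (iii), use $(\sqrt s-\sqrt t)^2\le s\log(s/t)-s+t$ with $s=\rho(x)$ and $t=(\chi_\ell*\rho)(z)$. Integrate against $\chi_\ell(x-z)\,dx\,dz$, then apply the triangle inequality through the point $z$.

For (iv), let $m=\mathbb EX>0$. By Jensen's inequality, the left-hand side is at most $m\log(1+\operatorname{Var}X/m^2)$. Conclude with $\log(1+y^2)\le y$. ∎

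We need a kernel that is a mixture of Gaussians and has a bounded logarithmic gradient. Let $\pi(ds)=\frac1{24}s^{-6}e^{-1/s}ds$ on $(0,\infty)$. This probability measure has finite moments of every real order less than $5$. Set
$$F^\varepsilon=\int P_{s\varepsilon^2}F\,\pi(ds)=\eta_\varepsilon*F,\qquad \eta(x)=c_d\big(1+|x|^2/4\big)^{-5-d/2},\qquad \tilde\eta=\eta*\eta.$$
Then $\tilde\eta$ is radial and $\tilde\eta(x)\le C(1+|x|)^{-d-10}$. Since $|\nabla\eta|\le C\eta$,
$$|\nabla\log F^\varepsilon|\le C/\varepsilon\qquad\text{whenever }F\ge0,\ F\not\equiv0.\tag{3.1}$$
For $b=T_k(\rho)$, we define
$$E_\varepsilon=H(b)-H(b^\varepsilon),\qquad D_\varepsilon=\int\tilde\eta_\varepsilon(h)\int|\delta_h(b^\gamma)|\,|\delta_hb|\,dx\,dh.$$

**Lemma 3.2.** *We have*
$$G(b,\varepsilon)\le CE_\varepsilon,\qquad \omega_2(b,\varepsilon)^2+\omega_r(b,\varepsilon)^r\le C(E_\varepsilon+D_\varepsilon),\qquad E_\varepsilon^r\le CD_\varepsilon,\tag{3.2}$$
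$$E_\varepsilon\le G(b,\ell)+C(\varepsilon/\ell)^{1/2}.\tag{3.3}$$

*Proof.* By convexity, $E_\varepsilon\ge\int G(b,\sqrt s\,\varepsilon)\,\pi(ds)\ge cG(b,\varepsilon)$.

Next, $|\delta_h(b^\gamma)|\ge|\delta_hb|^\gamma$, so $\omega_r(b,\varepsilon)^r\le CD_\varepsilon$ by Lemma 3.1(ii). Distinguishing whether the larger of the two values of $b$ exceeds $1$, we also have
$$|\delta_hb|^2\le|\delta_h(b^\gamma)||\delta_hb|+4|\delta_h\sqrt b|^2.$$
Together with Lemma 3.1(iii), this bounds $\omega_2$.

By parts (iv) and (ii) of Lemma 3.1, $E_\varepsilon\le C\omega_2(b,\varepsilon)\le C\omega_r(b,\varepsilon)\le CD_\varepsilon^{1/r}$.

Finally, $H(b^\varepsilon)\ge H((P_{\ell^2}b)^\varepsilon)$ and $\|(P_{\ell^2}b)^\varepsilon-P_{\ell^2}b\|_1\le C\varepsilon/\ell$. Lemma 3.1(i) gives (3.3). ∎

### 3.2 Estimate on the effective viscous flux

Equation (2.1) extends to $\beta=T_k$ and $\beta=\Phi\circ T_k$, with right derivatives. To see this, apply it to $n\int_0^{1/n}\beta(\cdot+y)\,dy$ and use dominated convergence. Therefore
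$$\partial_tb+\operatorname{div}(bu)=S:=k\,\mathbf 1_{\{b=k\}}\operatorname{div}u,\qquad \frac d{dt}H(b)=-\int b\operatorname{div}u+(1+\log k)\int S.\tag{3.4}$$

We choose $\varphi\in C_c^\infty(\Omega)$ such that $0\le\varphi\le1$, $|\nabla^i\varphi|\le C\varepsilon^{-i/4}$ for $i=1,2$, and $|\Omega\cap\{\varphi\ne1\}|\le C\varepsilon^{1/4}$. On the torus we take $\varphi=1$. We set $w=b-\tilde\eta_\varepsilon*b$.

**Proposition 3.3.** *For $0\le t_1<t_2\le T$,*
$$\Big|\int_{t_1}^{t_2}\!\!\int\varphi\,\big(\nu\operatorname{div}u-p(\rho)\big)\,w\,dx\,dt\Big|\le Ck\varepsilon^\sigma.$$

*Proof.* Let $\mathcal A=\nabla\Delta^{-1}(1-\tilde\eta_\varepsilon*)$. By Newton's theorem, $\mathcal A$ is the convolution with
$$\mathsf K(z)=c\,\frac z{|z|^d}\int_{|y|>|z|/\varepsilon}\tilde\eta(y)\,dy,\qquad |\mathsf K(z)|+|z||\nabla\mathsf K(z)|\le C|z|^{1-d}\big(1+|z|/\varepsilon\big)^{-10}.$$
Put $v=\mathcal Ab=\nabla\zeta$, where $\zeta=\Delta^{-1}w$ has mean zero. Then $\operatorname{div}v=w$ and $\|v\|_\infty+\|\zeta\|_{H^1}\le Ck\varepsilon$. By (3.4),
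$$\partial_tv+(u\cdot\nabla)v=\mathcal AS+\int\big((u(x)-u(x-z))\cdot\nabla\big)\mathsf K(z)\,b(x-z)\,dz.\tag{3.5}$$
For smooth $u$ and $b$, the integral representation of the commutator is an integration by parts. The general case follows by approximation.

Let $q=2\gamma/(\gamma-1)$. Since $\gamma>d/2$, the Gagliardo–Nirenberg inequality gives $\|F\|_q\le C\|F\|_2^{\sigma_0}\|F\|_{H^1}^{1-\sigma_0}$. Hence
$$\|\delta_zu\|_q\le C|z|^{\sigma_0}\|u\|_{H^1},\qquad \|\mathcal AS\|_q\le C\varepsilon^{\sigma_0}\|S\|_2.$$
Inserting these bounds in (3.5) yields
$$\|\partial_tv+(u\cdot\nabla)v\|_q\le Ck\varepsilon^{\sigma_0}\|u\|_{H^1}.\tag{3.6}$$

Take $\psi\in C_c^\infty(t_1,t_2)$ with $0\le\psi\le1$ and $\int|\psi'|\le2$. The field $\psi\varphi v$ is an admissible test function in (1.1b), as mollification shows. Indeed, $v\in C([0,T];W^{1,m})$ for every finite $m$, $\operatorname{div}v$ is bounded, and $\partial_tv\in L^2L^q$. On the other side, $\rho u\in L^2L^{q'}$, $p(\rho)\in L^\infty L^1$, and $\rho u\otimes u\in L^1L^m$ for some $m>1$.

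We use the identity $\int\nabla u:\nabla V=\int(\operatorname{div}u\operatorname{div}V+\operatorname{curl}u\cdot\operatorname{curl}V)$ and the fact that $\langle f_2,\psi\nabla(\varphi\zeta)\rangle=0$. This gives
$$\begin{aligned}\iint\psi\varphi(\nu\operatorname{div}u-p)w={}&\iint\psi\varphi\,\rho u\cdot\big(\partial_tv+(u\cdot\nabla)v\big)+\iint\psi'\varphi\,\rho u\cdot v\\&+\iint\psi\big[\rho(u\cdot\nabla\varphi)(u\cdot v)+(p-\nu\operatorname{div}u)\nabla\varphi\cdot v-\mu\operatorname{curl}u\cdot(\nabla\varphi\wedge v)\big]\\&+\langle f_1,\psi\varphi v\rangle-\langle f_2,\psi\zeta\nabla\varphi\rangle.\end{aligned}$$
As $1/\gamma+2/q=1$, the first term is at most $Ck\varepsilon^{\sigma_0}$ in modulus, by (3.6). Every other term is at most $Ck\varepsilon^{1/2}$. It remains to let $\psi$ increase to $1$. ∎

### 3.3 Estimate on the entropy gap

The entropy flux at scale $\varepsilon$ is
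$$\Pi_\varepsilon=\int\big((bu)^\varepsilon-b^\varepsilon u^\varepsilon\big)\cdot\nabla\log b^\varepsilon\,dx.$$
We set $k_0=\max\big(2,(2\gamma a_1/a_0)^{1/(\gamma-1)}\big)$.

**Proposition 3.4.** *For $k\ge k_0$ and $0\le t_1<t_2\le T$,*
$$E_\varepsilon(t_2)+c\int_{t_1}^{t_2}D_\varepsilon\le E_\varepsilon(t_1)+Ca_1\int_{t_1}^{t_2}E_\varepsilon+\int_{t_1}^{t_2}|\Pi_\varepsilon|+C\big(k^{-\kappa}+k^r\varepsilon^\sigma\big).\tag{3.7}$$

*Proof.* By conservation of mass, $b^\varepsilon$ has a positive lower bound on $[0,T]\times\mathbb T$. We may therefore multiply the averaged form of the first equation in (3.4) by $1+\log b^\varepsilon$. Subtracting the result from the second equation gives
$$\frac d{dt}E_\varepsilon=-\int w\operatorname{div}u-\Pi_\varepsilon+\Sigma,\qquad \Sigma=\int S\,\big(\log(k/b^\varepsilon)\big)^\varepsilon.\tag{3.8}$$

*The damping term.* We first claim that
$$\delta_hp(\rho)\,\delta_hb\ge\frac{a_0}{2\gamma}|\delta_h(b^\gamma)||\delta_hb|-4k_0a_1|\delta_h\sqrt b|^2.\tag{3.9}$$
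For $s<t$, assumption (1.2) gives $p(t)-p(s)\ge\frac{a_0}\gamma(t^\gamma-s^\gamma)-a_1(t-s)$. If $t\ge k_0$, the last term is absorbed by half of the first, because $t^\gamma-s^\gamma\ge t^{\gamma-1}(t-s)$. If $t\le k_0$, we use $(t-s)^2\le4k_0(\sqrt t-\sqrt s)^2$. This proves (3.9).

By symmetry of $\tilde\eta$,
$$\int\varphi\,p(\rho)w=\frac12\int\tilde\eta_\varepsilon(h)\int\big[\varphi\,\delta_hp(\rho)+p(\rho(\cdot+h))\,\delta_h\varphi\big]\delta_hb\,dx\,dh.$$
The term containing $\delta_h\varphi$ is $O(k\varepsilon^{3/4})$. To the other term we apply (3.9). Since $b=0$ outside $\Omega$ and $\partial\Omega$ is Lipschitz,
$$\int(1-\varphi)|\delta_h(b^\gamma)||\delta_hb|\,dx\le Ck^r(\varepsilon^{1/4}+|h|).$$
Also $|\int(1-\varphi)w\operatorname{div}u|\le Ck\varepsilon^{1/8}\|\operatorname{div}u\|_2$. Proposition 3.3 and Lemma 3.1(iii) now give
$$\int_{t_1}^{t_2}\!\!\int w\operatorname{div}u\ge2c\int_{t_1}^{t_2}D_\varepsilon-Ca_1\int_{t_1}^{t_2}E_\varepsilon-Ck^r\varepsilon^\sigma.\tag{3.10}$$

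*The truncation term.* By the Cauchy–Schwarz and Jensen inequalities, $|\Sigma|\le\|\operatorname{div}u\|_2Y^{1/2}$, where
$$Y=k^2\int(\mathbf 1_{\{b=k\}})^\varepsilon\log^2(k/b^\varepsilon).$$
Where $b^\varepsilon\ge k^{-3}$, the convexity of $-\log$ gives $k\log(k/b^\varepsilon)\le8(\log k)(k-b^\varepsilon)$. This region therefore contributes at most
$$64\log^2k\int\tilde\eta_\varepsilon(h)\int\mathbf 1_{\{b=k\}}|\delta_hb|^2\,dx\,dh\le64\,k^{1-\gamma}(\log^2k)\,D_\varepsilon.$$
Where $b^\varepsilon<k^{-3}$, we use $k(\mathbf 1_{\{b=k\}})^\varepsilon\le b^\varepsilon$. The integrand is then at most $Ck(b^\varepsilon)^{2/3}\le C/k$. By Young's inequality,
$$|\Sigma|\le cD_\varepsilon+Ck^{-\kappa}\big(1+\|\operatorname{div}u\|_2^2\big).$$
Together with (3.8) and (3.10), this proves (3.7). ∎

## 4 Proof of the regularity results

### 4.1 Control of the entropy flux

In this subsection the time is fixed. We write $b_\tau=P_\tau b$, $u_\tau=P_\tau u$, and
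$$i_\tau=\frac{|\nabla b_\tau|^2}{b_\tau},\qquad R_\ell=\int_0^{\ell^2}i_\tau\,d\tau,\qquad N=\sup_{\tau>0}|\nabla u_\tau|.$$
The maximal theorem gives $\|N\|_2\le C\|\nabla u\|_2$. With $m(y)=\min(y,1/y)$, we also set
$$\alpha_\varepsilon(F)^2=\sum_\xi m(\varepsilon|\xi|)|\hat F(\xi)|^2,\qquad W_\ell=[\ell^2,\ell^{3/2}],\qquad \bar\alpha_\ell^2=\int_{W_\ell}\alpha_\varepsilon(\nabla u)^2\,\frac{d\varepsilon}\varepsilon.$$
The intervals $W_{\ell_j}$ are disjoint, so
$$\sum_j\bar\alpha_{\ell_j}^2\le2\|\nabla u\|_2^2.\tag{4.1}$$

**Lemma 4.1.** *We have $\|R_\ell\|_1=G(b,\ell)$ and $\|R_\ell\|_r\le C\omega_r(b,\ell)$.*

The equality is the definition of $G$. The inequality is proved in Appendix A.

**Proposition 4.2.** *We have*
$$\int_{W_\ell}|\Pi_\varepsilon|\frac{d\varepsilon}\varepsilon\le C\int NR_\ell\,dx+C\bar\alpha_\ell\,\omega_2(b,\ell)+Ck\ell^{1/4}\|\nabla u\|_2.$$

*Proof.* Differentiating $y\mapsto P_{\tau-y}(b_yu_y)$ gives
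$$P_\tau(bu)-b_\tau u_\tau=2\int_0^\tau P_{\tau-y}(\nabla u_y\nabla b_y)\,dy.$$
Writing $\tau=s\varepsilon^2$, we obtain
$$(bu)^\varepsilon-b^\varepsilon u^\varepsilon=\int\big[2\tau\nabla u_\tau\nabla b_\tau+Q_\tau+(b_\tau-b^\varepsilon)(u_\tau-u^\varepsilon)\big]\pi(ds),\tag{4.2}$$
where
$$Q_\tau=2\int_0^\tau\big[P_{\tau-y}(\nabla u_y\nabla b_y)-\nabla u_\tau\nabla b_\tau\big]dy.$$

*The two remainders.* The integrand in $Q_\tau$ is a covariance. By the Cauchy–Schwarz inequality, its $L^1$ norm is at most $(\|\nabla u_y\|_2^2-\|\nabla u_\tau\|_2^2)^{1/2}\|\nabla b_y\|_2$. We have the elementary bounds
$$\int_0^\tau\Big(\frac\tau y\Big)^{1/2}\big(e^{-2y|\xi|^2}-e^{-2\tau|\xi|^2}\big)dy\le C\tau\,m(\sqrt\tau|\xi|),\qquad \int_0^\tau\Big(\frac y\tau\Big)^{1/2}|\xi|^2e^{-2y|\xi|^2}dy\le Cm(\sqrt\tau|\xi|).$$
The Cauchy–Schwarz inequality in $y$ then gives
$$\|Q_\tau\|_1\le C\sqrt\tau\,\alpha_{\sqrt\tau}(\nabla u)\,\alpha_{\sqrt\tau}(b)\le C(1+s)\,\varepsilon\,\alpha_\varepsilon(\nabla u)\,\alpha_\varepsilon(b).$$
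Next, $|e^{-sy^2}-\int e^{-s'y^2}\pi(ds')|\le C(s+s^{-1})m(y)^2$. Hence
$$\|b_\tau-b^\varepsilon\|_2\le C(s+s^{-1})\,\alpha_\varepsilon(b),\qquad \|u_\tau-u^\varepsilon\|_2\le C(s+s^{-1})\,\varepsilon\,\alpha_\varepsilon(\nabla u).$$
By (3.1), the last two terms of (4.2) contribute at most $C\alpha_\varepsilon(\nabla u)\alpha_\varepsilon(b)$ to $|\Pi_\varepsilon|$. Splitting the frequencies at $1/\ell$ and using Lemma 3.1(ii),
$$\int_{W_\ell}\alpha_\varepsilon(b)^2\frac{d\varepsilon}\varepsilon\le2\sum_\xi\min(\ell^{3/2}|\xi|,1)|\hat b(\xi)|^2\le C\big(\omega_2(b,\ell)^2+k^2\ell^{1/2}\big).$$
The remainders therefore satisfy the claimed bound.

*The main term.* Since $|\nabla b_\tau|=\sqrt{i_\tau b_\tau}$ and $\int b_\tau\,\pi(ds)=b^\varepsilon$,
$$\int s|\nabla b_\tau|\,\pi(ds)\le\Big(b^\varepsilon\int s^2i_\tau\,\pi(ds)\Big)^{1/2},\qquad |\nabla b^\varepsilon|\le\Big(b^\varepsilon\int i_\tau\,\pi(ds)\Big)^{1/2}.$$
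The first term of (4.2) thus contributes to $|\Pi_\varepsilon|$ at most
$$\int N\int(1+s^2)\,\varepsilon^2i_{s\varepsilon^2}\,\pi(ds)\,dx.$$
The Cauchy–Schwarz inequality for the heat kernel gives $i_\tau\le dk/(2\tau)$. Therefore
$$\int_{W_\ell}\varepsilon^2i_{s\varepsilon^2}\frac{d\varepsilon}\varepsilon\le\frac1{2s}\int_0^{s\ell^3}i_\tau\,d\tau\le\frac{R_\ell+Ck\log^+(s\ell)}{2s}\le\frac{R_\ell}{2s}+Ck\ell.$$
Integration against $(1+s^2)\pi(ds)$ and $N\,dx$ completes the proof. ∎

### 4.2 Passing from one scale to the next

*Proof of Theorem 2.2.* Fix an integer $n\ge4/\kappa$. For a given $J$, take $k=2^{nJ}$, so that $k^{-\kappa}\le16^{-J}$. Since $G\le C$, we may assume that $J$ is large, and in particular that $k\ge k_0$. With this single truncation level, define
$$X_j=\sup_{t\le T}G(b(t),\ell_j)+\int_0^T\big(\omega_2(b,\ell_j)^2+\omega_r(b,\ell_j)^r\big)dt.$$
Clearly $X_j\le Ck^r$.

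Let $\varepsilon\in W_{\ell_j}$, so that $\varepsilon\ge\ell_{j+1}$. Apply Gronwall's lemma to (3.7), then Lemma 3.2 and Lemma 3.1(i). This gives
$$X_{j+1}\le C\Big(G(\rho_0,\ell_j)+\int_0^T|\Pi_\varepsilon|\,dt+k^{-\kappa}+k^r\ell_j^\sigma\Big).$$
We average this inequality over $W_{\ell_j}$, whose measure for $d\varepsilon/\varepsilon$ is $2^{j-1}$, and use Proposition 4.2.

Let $\vartheta\in(0,1)$ and $r'=r/(r-1)<2$. Splitting $N$ at the level $\vartheta2^j$, Lemma 4.1 and Young's inequality give
$$2^{-j}\int NR_{\ell_j}\le\vartheta\,G(b,\ell_j)+\vartheta\,\omega_r(b,\ell_j)^r+C_\vartheta2^{-jr'}\int_{\{N>\vartheta2^j\}}N^{r'}.$$
Likewise,
$$2^{-j}\bar\alpha_{\ell_j}\,\omega_2(b,\ell_j)\le\vartheta\,\omega_2(b,\ell_j)^2+\vartheta^{-1}4^{-j}\bar\alpha_{\ell_j}^2.$$
We arrive at
$$X_{j+1}\le C_*\vartheta X_j+C_\vartheta\big(G(\rho_0,\ell_j)+4^{-j}c_j+k^{-\kappa}+k^r\ell_j^\sigma\big),\tag{4.3}$$
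where $C_*$ does not depend on $\vartheta$, and
$$c_j=\int_0^T\Big(\bar\alpha_{\ell_j}^2+2^{j(2-r')}\int_{\{N>\vartheta2^j\}}N^{r'}dx\Big)dt.$$
These numbers do not depend on $J$. Because $r'<2$, the sum of $2^{j(2-r')}$ over $\{j:2^j<N/\vartheta\}$ is at most $C_\vartheta N^{2-r'}$. With (4.1), this yields $\sum_jc_j\le C_\vartheta K$.

We now fix $\vartheta$ so that $C_*\vartheta\le2^{-2nr-8}$, and iterate (4.3) from $j_0=\lfloor J/2\rfloor$ to $J$. The starting term satisfies $(C_*\vartheta)^{J-j_0}X_{j_0}\le C16^{-J}$. For $j\ge j_0$, we have
$$k^r\ell_j^\sigma\le2^{nrJ}\exp(-\sigma2^{j_0})\le C16^{-J}.$$
Hence
$$X_J\le C16^{-J}+C\sum_{j=0}^J8^{j-J}\big(G(\rho_0,\ell_j)+4^{-j}c_j\big).$$
By Lemma 3.1(i), $G(\rho(t),\ell_J)\le X_J+C16^{-J}$. This proves (2.3), after replacing $c_0$ by $c_0+1$.

Finally, Fubini's theorem and the bound $G(\rho,1)\le C$ give
$$c\sum_j4^jG(\rho,\ell_j)\le\mathcal I_{\log}(\rho)\le C\Big(1+\sum_j4^jG(\rho,\ell_j)\Big).\tag{4.4}$$
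Multiplying (2.3) by $4^J$ and summing over $J$ gives (2.2). ∎

*Proof of Corollary 2.3.* We have $G(\rho,\ell)\le\mathcal I_{\log}(\rho)/(2\log\ell)^2$, so the first bound follows from (2.2) and Lemma 3.1(iii). The second follows from (4.4) and parts (ii) and (iii) of that lemma. If $\rho_0\in W^{s,1}$ with $0<s<1$, which includes $BV$ data, then
$$G(\rho_0,\ell)\le C\|\rho_0-P_{\ell^2}\rho_0\|_1^{1/2}\le C\ell^{s/2}.$$
Hence $\mathcal I_{\log}(\rho_0)<\infty$ by (4.4). ∎

### 4.3 Large times

*Proof of Theorem 2.5.* We may assume that $\Lambda=|\log\ell|$ is large. Take $k=\Lambda^{1/2}$. Let $e(t)$ be the average of $E_\varepsilon(t)$ over $W_{\sqrt\ell}=[\ell,\ell^{3/4}]$ for the measure $d\varepsilon/\varepsilon$.

By Lemma 4.1 and Proposition 4.2, the average of $|\Pi_\varepsilon|$ is at most $Ck\Lambda^{-1}\|\nabla u\|_2$. By (3.2) and Jensen's inequality, the average of $D_\varepsilon$ is at least $ce^r$. Since $a_1=0$, (3.7) gives
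$$e(t')+c\int_t^{t'}e^r\le e(t)+\vartheta\quad\text{for }t\le t'\le t+1,\qquad \vartheta=C\Lambda^{-\kappa/2}\le1.$$
In particular $e\ge e(t+1)-\vartheta$ on $[t,t+1]$, and therefore
$$e(t+1)+c\,(e(t+1)-\vartheta)_+^r\le e(t)+\vartheta.$$
Let $y_n=(e(n)-C_1\vartheta^{1/r})_+$, where $c(C_1-1)^r=1$. Then $y_{n+1}+cy_{n+1}^r\le y_n$ and $y_0\le C$. This implies $y_n\le C(1+n)^{-1/\gamma}$.

Since $G(\rho(t),\ell)\le Ce(t)+Ck^{-\kappa}$, the theorem follows with $\theta=\kappa/(2r)$. ∎

## 5 Proof of the optimality result

As in [1, 10], we place an exponentially mixing flow in a set of small volume. The additional difficulty is that the divergence of the velocity is now dictated by the pressure, so the mixing mechanism must survive a compressible perturbation.

### 5.1 A planar flow

We work on $\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$. For a function $m$ with mean zero, set $\|m\|_*^2=\sum_{\xi\ne0}|\xi|^{-1/2}|\hat m(\xi)|^2$. Let $\mathsf e(s)=(\cos s,\sin s)$ and, for $y,y'\in\mathbb R^2$,
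$$\phi_y(x)=(x_1+y\cdot\mathsf e(x_2),\,x_2),\qquad \phi'_{y'}(x)=(x_1,\,x_2+y'\cdot\mathsf e(x_1)).$$

**Lemma 5.1.** *There is a constant $C_0$ with the following property. For every $A\ge1$ and every $m\in L^2(\mathbb T^2)$ with mean zero, there are $y,y'$ with $|y|,|y'|\le A$ such that*
$$\|m\circ(\phi'_{y'}\circ\phi_y)^{-1}\|_*\le C_0A^{-1/4}\|m\|_*.$$

The proof is given in Appendix B.

**Proposition 5.2.** *There are $a\in(0,1/2]$ and $c,C>0$ such that, for all large $n$, the system*
$$\partial_t\varrho+\operatorname{div}(\varrho U)=0,\qquad \nu\operatorname{div}U=\varrho^\gamma-\bar p(t),\qquad \varrho(0)=\varrho_0:=1+a\cos x_1,$$
*where $\bar p$ is the mean of $\varrho^\gamma$, has a smooth solution on $[0,1]\times\mathbb T^2$ satisfying*
$$|\varrho-1|\le a,\qquad \|U\|_{C^1(\mathbb T^2)}\le Cn,\qquad \|\partial_tU\|_2\le Cn^2,\qquad \omega_2(\varrho(1),2^{-n})\ge c.$$

*Proof.* *Step 1: the density along trajectories.* Let $g(t,x)$ solve
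$$\nu\,\partial_t\log g=\bar p(t)-g^\gamma,\qquad \bar p=\frac{\int g^\gamma\varrho_0/g}{\int\varrho_0/g},\qquad g(0)=\varrho_0.$$
Since $\bar p$ is a weighted mean of $g^\gamma$, we have $|g-1|\le a$, and $\int\varrho_0/g=|\mathbb T^2|$ for all $t$. For $t\le1$, $g(t)$ is a function of $\varrho_0$ whose derivative lies between two positive constants. Hence $|\nabla g|\le Ca$ and $\|g(1)-1\|_2\ge ca$.

For any smooth solution of the system, with flow $X_t$, uniqueness for this differential equation gives
$$\varrho(t,X_t)=g(t),\qquad \det DX_t=\varrho_0/g(t).\tag{5.1}$$
The function $g$ is therefore known before the velocity is chosen.

*Step 2: the velocity.* We take
$$U=V+W,\qquad W=\nu^{-1}\nabla\Delta^{-1}(\varrho^\gamma-\bar p).$$
Fix $0\le\chi\in C_c^\infty(0,1/2)$ with $\int\chi=1$. On the interval $[(i-1)/n,i/n]$, $1\le i\le n$, let
$$V=n\chi(nt-i+1)\,\big(y_i\cdot\mathsf e(x_2),0\big)+n\chi(nt-i+\tfrac12)\,\big(0,y_i'\cdot\mathsf e(x_1)\big),\qquad |y_i|,|y_i'|\le A.$$
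The flow of $V$ over this interval is $\psi_i=\phi'_{y_i'}\circ\phi_{y_i}$.

The resulting equation for $\varrho$ has a local smooth solution, which continues as long as $\nabla U$ and $\nabla\varrho$ remain bounded. This follows from the usual $H^s$ energy method, as for the vorticity equation [21].

Let $L(t)=\int_0^t\|\nabla U\|_\infty$. By (5.1), $\|\nabla\varrho\|_\infty\le Cae^{L}$. We recall the classical logarithmic estimate for functions with mean zero:
$$\|\nabla\Delta^{-1}F\|_{C^1}\le C\|F\|_\infty\log\big(e+\|\nabla F\|_\infty/\|F\|_\infty\big).$$
It gives $\|W\|_{C^1}\le Ca(1+L)$, so that $L'\le CAn+Ca(1+L)$. The solution therefore exists on $[0,1]$, with
$$L\le CAn,\qquad \|W\|_{C^1}\le CaAn.$$
These constants do not depend on $a$, $A$, $n$ or the vectors $y_i,y_i'$.

*Step 3: choice of the shears.* Let $Y_i$ be the flow of $U$ over the $i$-th interval. On that interval, $\int\|V\|_{C^2}\,dt\le CA$ and $\int\|W\|_{C^1}\,dt\le CaA$. Gronwall's lemma gives $\|Y_i-\psi_i\|_{C^1}\le C(A)\,a$.

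For $a$ small in terms of $A$, we thus have $Y_i=Z_i\circ\psi_i$ with $|DZ_i-\mathrm{Id}|\le1/2$. Composition with $Z_i$ is bounded for the Gagliardo seminorm of $H^{1/4}$. By duality, the push-forward by $Z_i$ is bounded for $\|\cdot\|_*$, by a universal constant $C_1$. We fix $A$ with $C_1C_0A^{-1/4}\le1/2$, and then fix $a$.

The function $m_0=\varrho_0(1/g(1)-1)$ has mean zero. Let $m_i$ be the push-forward of the density $m_0$ by $X_{i/n}$. We choose $y_i,y_i'$ successively, by applying Lemma 5.1 to $m_{i-1}$. Then $\|m_i\|_*\le\frac12\|m_{i-1}\|_*$.

By (5.1), $m_n=1-\varrho(1)$. Consequently
$$\|\varrho(1)-1\|_*\le C2^{-n},\qquad \|\varrho(1)-1\|_2\ge ca.$$
The frequencies $|\xi|\le2^n$ carry at most $C2^{-3n/2}$ of the squared $L^2$ norm. Lemma 3.1(ii) then gives $\omega_2(\varrho(1),2^{-n})\ge c$ for large $n$.

Finally, $|\partial_tV|\le Cn^2$. The identity $\partial_t\varrho^\gamma=-\operatorname{div}(\varrho^\gamma U)-(\gamma-1)\varrho^\gamma\operatorname{div}U$ gives $\|\partial_tW\|_2\le Cn$. ∎

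### 5.2 Localization in a thin layer

*Proof of Theorem 2.4.* We first extend $U$ to $\mathbb T^2\times\mathbb R$, with variables $(z',z_3)$. For $|z_3|\le1$, let $\mathbf U=(U,0)$. For $|z_3|>1$, let
$$\mathbf U=(\partial_3\Theta,-\operatorname{div}'\Theta),\qquad \Theta=\operatorname{sgn}(z_3)\,(|z_3|-1)\,\chi_0\big((|z_3|-1)(1-\Delta')^{1/2}\big)U,$$
where $\chi_0$ is smooth, equals $1$ near $0$, and vanishes on $[1,\infty)$.

The field $\mathbf U$ is continuous, is divergence-free for $|z_3|>1$, and vanishes for $|z_3|\ge2$. A computation on each Fourier mode shows that the linear map $U\mapsto\mathbf U$ is bounded in $L^2$ and in $H^1$.

For $x_3\in(-\pi,\pi]$, define
$$u_n(t,x)=n^{-2}\mathbf U(t,n^2x),\qquad \rho_n(t,x)=\begin{cases}\varrho(t,n^2x')&\text{if }|x_3|<n^{-2},\\1&\text{otherwise.}\end{cases}$$
The normal velocity vanishes on the two interfaces, so (2.1) holds. The initial densities are bounded in $BV$. By Proposition 5.2,
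$$\|u_n\|_{H^1}^2\le Cn^{-2}\|U\|_{H^1}^2\le C,\qquad \|\partial_tu_n\|_2\le Cn^{-3}\|\partial_tU\|_2\le C.$$

The function $F_n=\nu\operatorname{div}u_n-\rho_n^\gamma$ equals $-\bar p(t)$ in the layer and $-1$ outside it. Hence $\nabla F_n$ is a measure of bounded total variation. Equation (1.1b) holds with
$$f_1=\rho_n\big(\partial_tu_n+(u_n\cdot\nabla)u_n\big)-\nabla F_n,\qquad f_2=\mu\operatorname{curl}\operatorname{curl}u_n.$$
Both satisfy the bounds of Definition 2.1 uniformly in $n$.

Using horizontal translations only,
$$\omega_2(\rho_n(1),2^{-n})^2\ge2n^{-2}\,\omega_2(\varrho(1),2^{-n})^2\ge cn^{-2}.$$
Since $1/2\le\rho_n\le3/2$, the same bound holds for $\sqrt{\rho_n(1)}$.

By Lemma 3.1(iii), $G(\rho_n(1),2^{-n})\ge cn^{-2}$. The functional with weight $|\log\tau|^\theta$ is therefore at least $cn^{\theta-2}$ at time $1$. At time $0$ it is bounded, because $G(\rho_n(0),\ell)\le C\ell^{1/2}$. ∎

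## A Control of the square function, proof of Lemma 4.1

We use Garsia's argument for increasing processes [17]. Let $\tau_0=\ell^2$. Let $B_t$ be the Brownian motion on $\mathbb T$ with generator $\Delta$ and uniform initial law, and let $(\mathcal F_t)$ be its filtration. Then $M_t=b_{\tau_0-t}(B_t)$ is a bounded martingale on $[0,\tau_0]$.

For $\tau_1<\tau_0$, define the bounded increasing process
$$A_t=\int_0^{\min(t,\tau_1)}i_{\tau_0-y}(B_y)\,dy.$$
Since $(\Delta-\partial_\tau)\Phi(b_\tau)=i_\tau$, Lemma 3.1(iv) gives
$$\mathbb E[A_{\tau_0}-A_t\mid\mathcal F_t]\le\mathbb E[\Phi(M_{\tau_0})\mid\mathcal F_t]-\Phi(M_t)\le Z_t:=\mathbb E\big[|M_{\tau_0}-M_0|^2\mid\mathcal F_t\big]^{1/2}.$$

We take expectations in the identity $A_{\tau_0}^r=r\int_0^{\tau_0}(A_{\tau_0}-A_t)\,d(A_t^{r-1})$, conditioning the integrand on $\mathcal F_t$. This yields
$$\mathbb EA_{\tau_0}^r\le r\,\mathbb E\big[A_{\tau_0}^{r-1}\sup_tZ_t\big].$$
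As $r>2$, Doob's inequality applies in $L^{r/2}$. With Hölder's inequality and Lemma 3.1(ii),
$$\|A_{\tau_0}\|_{L^r}\le C\|M_{\tau_0}-M_0\|_{L^r}\le C\|b(B_{\tau_0})-b(B_0)\|_{L^r}+C\|b-b_{\tau_0}\|_r\le C\omega_r(b,\ell).$$

By reversibility,
$$\mathbb E[A_{\tau_0}\mid B_{\tau_0}=x]=\int_{\tau_0-\tau_1}^{\tau_0}P_\tau i_\tau(x)\,d\tau.$$
Letting $\tau_1\to\tau_0$, we obtain $\|\int_0^{\tau_0}P_\tau i_\tau\,d\tau\|_r\le C\omega_r(b,\ell)$. Finally, the Cauchy–Schwarz inequality gives $i_{2\tau}\le P_\tau i_\tau$, so that $R_\ell\le2\int_0^{\tau_0}P_\tau i_\tau\,d\tau$. ∎

## B Contraction by two shears, proof of Lemma 5.1

The shears are those of Pierrehumbert [24], with random amplitudes and phases. Decay of negative Sobolev norms in expectation is studied in [3], and averaging the Fourier spectrum over the phases is used for this purpose in [5]. We give a direct proof of the one-step statement that we need.

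Let $y$ and $y'$ be independent and uniformly distributed in the disc of radius $A$. Write
$$e^{-i\xi_1y\cdot\mathsf e(s)}=\sum_jc_je^{ijs}.$$
A rotation of $y$ by an angle $\alpha$ multiplies $c_j$ by $e^{-ij\alpha}$. Hence $\mathbb E\,c_j\overline{c_{j'}}=0$ for $j\ne j'$.

In expectation, the first shear therefore moves the spectral mass $|\hat m(\xi)|^2$ from $\xi$ to $\xi'=(\xi_1,\xi_2+j)$ with probability $\mathbb E|c_j|^2$. There is no move if $\xi_1=0$. The second shear acts in the same way on the first coordinate, and leads to a frequency $\xi''$. It suffices to prove
$$\mathbb E|\xi''|^{-1/2}\le CA^{-1/2}|\xi|^{-1/2}\qquad\text{for all }\xi\ne0.\tag{B.1}$$

For $z=A|\xi_1|\ge1$, we claim that
$$\mathbb E|c_j|^2\le\frac{Cz}{z^2+j^2}.\tag{B.2}$$
The law of $y$ is dominated by a multiple of the centered Gaussian law with covariance $A^2\,\mathrm{Id}$. Hence
$$\mathbb E|c_j|^2\le C\iint e^{-z^2|\mathsf e(s)-\mathsf e(s')|^2/2}\,ds\,ds'\le C/z.$$
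If $|j|\ge2z$, one integration by parts gives $|c_j|\le Cz/j^2$. These two bounds prove (B.2).

Let $l\in\mathbb Z$. Treating separately the indices with $|l+j|<(z+|l|)/4$, we deduce from (B.2) that
$$\sum_j\mathbb E|c_j|^2\,(1+|l+j|)^{-1/2}\le C(z+|l|)^{-1/2},\qquad \mathbb E|c_{-l}|^2\le C(z+|l|)^{-1}.\tag{B.3}$$

We apply (B.3) to the second shear. Given $\xi'$, the expectation of $|\xi''|^{-1/2}$ is at most $CA^{-1/2}(1+|\xi_2'|)^{-1/2}$ if $\xi_2'\ne0$, and at most $1$ if $\xi_2'=0$. If $\xi_1=0$, then $\xi'=\xi$ and (B.1) follows.

If $\xi_1\ne0$, we apply (B.3) to the first shear, with $l=\xi_2$. This gives
$$\mathbb E|\xi''|^{-1/2}\le CA^{-1/2}(z+|\xi_2|)^{-1/2}+C(z+|\xi_2|)^{-1}.$$
Since $z+|\xi_2|\ge\max(A,|\xi|)$, this is (B.1). ∎
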